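\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}

\title{Nearly polynomial bounds for approximate subgroups of residually soluble groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbf H}
\newcommand{\II}{\mathbf I}
\newcommand{\T}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\hgt}{ht}
\numberwithin{equation}{section}

\begin{document}
\begin{abstract}
We show that a $K$-approximate subgroup of a residually soluble group is covered by $\exp(O_\eps(\log^{1+\eps}K))$ cosets of a finite-by-nilpotent subgroup, for every $\eps>0$. The exponent $1+\eps$ cannot be lowered below $1$, and no bound on the derived length or the step is assumed. The main ingredient holds in every group: a $K$-approximate group $A$ is covered by $\exp(O_\eps(m^\eps\log^{1+\eps}K))$ translates of a set $S$ with $|S^m|\le K^{O_\eps(1)}|A|$. We also obtain a nearly polynomial form of Marton's conjecture in all finite soluble groups of bounded exponent.
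\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $G$ be a group. A finite set $A\subseteq G$ is a \emph{$K$-approximate subgroup} if it is symmetric and $A^2$ is covered by $K$ left translates of $A$. Throughout, symmetric sets contain the identity and $K\ge3$. The qualitative structure of such sets is known.

\begin{theorem}[Breuillard--Green--Tao \cite{bgt}]\label{thm:bgt}
Every $K$-approximate subgroup $A$ of a group is covered by $O_K(1)$ left cosets of a subgroup $C$ that has a normal subgroup $H\subseteq A^{12}$ with $C/H$ nilpotent of step $O_K(1)$.
\end{theorem}

The central quantitative question, which goes back to Helfgott and Lindenstrauss, is how many cosets are needed. The proof in \cite{bgt} gives no bound. Tointon \cite{toi} showed that $\exp(K^{O(1)})$ cosets suffice in a residually nilpotent group, with $H\subseteq A^{O_K(1)}$ and step at most $K^6$, and raised the question of the optimal bounds. Other results assume a bound on the step \cite{toi.nilp,toi.polylog}, on the derived length \cite{tao.solv} or on the dimension of a linear representation \cite{bg,gh}, and their constants depend on that bound. We determine the logarithm of the number of cosets up to a factor $(\log K)^{o(1)}$, in a class containing all soluble groups and all residually nilpotent groups.

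\begin{theorem}\label{thm:main}
Let $\eps>0$, let $G$ be a residually soluble group, and let $A$ be a $K$-approximate subgroup of $G$. Then there are subgroups $H\lhd C\subseteq G$ such that
\begin{enumerate}
\item $H\subseteq A^{O_{K,\eps}(1)}$;
\item $C/H$ is nilpotent of step $O_\eps(\log^{1+\eps}K)$;
\item $A$ is covered by $\exp(O_\eps(\log^{1+\eps}K))$ left cosets of $C$.
\end{enumerate}
\end{theorem}

\begin{remark*}
The standard symmetric generating set of a free group shows that $\Omega(K)$ cosets may be needed. We do not know whether (3) holds with $\eps=0$. In arbitrary groups it does not, by examples of Breuillard--Tointon and Eberhard discussed in \cite[\S1]{toi}. The constants in (2) and (3) are effective, although very large. The power of $A$ in (1) comes from a compactness argument, and we give no bound for it.
\end{remark*}

\bigskip\noindent\textsc{A theorem for arbitrary groups.} The main step makes no assumption on the ambient group.

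\begin{theorem}\label{thm:slow}
Let $\eps>0$ and $m\ge1$, and let $A$ be a finite symmetric subset of any group with $|A^3|\le K|A|$. Then there is a symmetric set $S\subseteq A^4$ such that
\[
|S^m|\le K^{O_\eps(1)}|A|
\]
and $A$ is covered by $\exp(O_\eps(m^\eps\log^{1+\eps}K))$ left translates of $S$.
\end{theorem}

The standard way to produce a set of slow growth in a non-abelian group is the lemma of Sanders and Croot--Sisask \cite{cs}, which underlies Theorem \ref{thm:bgt}. In the form \cite[Proposition 4.1]{sanders} it gives the stronger conclusion $S^m\subseteq A^4$, but with $|S|\ge\exp(-O(m^2\log^2K))|A|$. Theorem \ref{thm:slow} lowers the exponent of $\log K$ to $1+\eps$ and that of $m$ to $\eps$. In abelian groups Raghavan \cite{rag} obtained slow growth at a cost of $K^{O(\log\log K)}$, using the sums and fibres of Gowers, Green, Manners and Tao \cite{ggmt}. These two papers are the closest precursors of our argument.

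\begin{remark*}
Product theorems are normally used to prove diameter bounds. Theorem \ref{thm:slow} gives a converse. If every connected Cayley graph of every subgroup of $G$ has diameter at most $m$, then $S^m=\langle S\rangle$. So $A$ is covered by $\exp(O_\eps(m^\eps\log^{1+\eps}K))$ cosets of a subgroup of order at most $K^{O_\eps(1)}|A|$.
\end{remark*}

\bigskip\noindent\textsc{Groups of bounded exponent.} Marton's conjecture, proved in \cite{ggmt,ggmt2}, says that a $K$-approximate subgroup $A$ of an abelian group of exponent $r$ is covered by $K^{O_r(1)}$ cosets of a subgroup of order at most $|A|$. In residually nilpotent groups, \cite{toi} covers $A$ by $K^{35K^6+2}$ cosets of a subgroup contained in $A^{O(rK^6)}$; see also \cite{jkr} for groups of step $2$. We come close to the abelian bound, with all constants effective.

\begin{theorem}\label{thm:exp}
Let $\eps>0$, let $G$ be a residually soluble group whose elements have order at most $r$, and let $A$ be a $K$-approximate subgroup of $G$. Then $A$ is covered by $\exp(O_\eps(r^\eps\log^{1+\eps}K))$ left cosets of a subgroup of order at most $|A|$ contained in $A^{O_\eps((r\log K)^{O(1)})}$.
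\end{theorem}

\bigskip\noindent\textsc{Outline of the paper.} Section \ref{sec:back} lists the results that we quote. In Section \ref{sec:tri} we develop a calculus of sums and fibres in an arbitrary group, and in Section \ref{sec:slow} we use it to prove Theorem \ref{thm:slow}. Sections \ref{sec:series} and \ref{sec:sol} describe the soluble groups generated by sets of slow growth. Section \ref{sec:resid} contains the proofs of Theorems \ref{thm:main} and \ref{thm:exp}.

\section{Background on entropy and approximate groups}\label{sec:back}
All random variables are finitely supported. We write $\HH$ for Shannon entropy and $\II$ for mutual information, and use the chain rule and data processing freely. For independent group-valued $X,Y,W$ we have Ruzsa's triangle inequality
\begin{equation}\label{eq:ruzsa}
\HH(XY^{-1})+\HH(W)\le\HH(XW)+\HH(YW).
\end{equation}
Indeed, each of $(X,Y)$ and $(XW,YW)$ determines $XY^{-1}$, and together they determine $(X,Y,W)$, so this is an instance of submodularity.

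For a finite symmetric set $S$ and a subgroup $M$ we have
\begin{equation}\label{eq:fib}
|S|\le|SM/M|\,|S^2\cap M|,\qquad |S^jM/M|\,|S^k\cap M|\le|S^{j+k}|.
\end{equation}
If $|S^3|\le K|S|$ then $|S^k|\le K^k|S|$. Ruzsa's covering lemma says that a finite set $A$ is covered by $|AB^{-1}|/|B|$ left translates of $B^{-1}B$. See \cite{tao.prod} for these two facts. Sections \ref{sec:series} and \ref{sec:sol} also use the following results.

\begin{enumerate}
\item[(GR)] (Green--Ruzsa \cite{gr}.) If $W$ is a finite symmetric subset of an abelian group and $|2W|\le K|W|$, then $W\subseteq F+P\subseteq O_K(1)W$. Here $F$ is a subgroup and $P=\{\sum_{i\le n}a_iv_i:|a_i|\le L_i\}$ with $n=O_K(1)$.
\item[(Ma)] (Mahler; see \cite[\S3.5]{tv}.) Given a lattice and a symmetric convex body $B$ in $\R^n$, there is a basis of the lattice and a coordinate box $B'$ in that basis with $B'\subseteq B\subseteq O_n(1)B'$.
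\item[(Za)] (Zassenhaus, Newman \cite{newman}.) A soluble subgroup of $GL_n$ over any field has derived length $O(\log2n)$.
\item[(Mi)] (Minkowski; see \cite[Chapter IX]{intmat}.) A finite subgroup of $GL_n(\Z)$ has order at most $(2n)!$.
\item[(BM)] (Blanksby--Montgomery \cite{bm}.) A non-zero algebraic integer of degree $n$ that is not a root of unity has a conjugate of modulus greater than $1+(30n^2\log6n)^{-1}$.
\end{enumerate}

\section{Sums and fibres in an arbitrary group}\label{sec:tri}
We look for a random element $z$ of large entropy that nearly preserves the law of another random element $x$. In an abelian group one improves $z$ by passing either to a sum $z+z'$ or to a fibre $(z\mid z+z')$. The fibring inequality of \cite{ggmt} says that on average this does not increase the doubling of $z$. In a general group the corresponding inequality acquires a term that measures conjugation, and it cannot be iterated.

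We therefore replace doubling by a quantity, the \emph{twist}, that already includes conjugation by a large random element. Its fibring inequality has an error term only as large as the failure of $z$ to preserve the law of that element.

Fix a group $G$ and a finite symmetric set $A\subseteq G$. Let $a$ be uniform on $A$ and independent of everything else. A \emph{triangle} is a triple $\T=(E,z,x)$ of random variables with $z,x\in G$. We call $E$ the \emph{environment} and put $y=zx$. \emph{All entropies and informations are conditioned on the environments present}, and we omit these from the notation. Define
\begin{gather*}
\alpha=\II(z;x),\qquad\beta=\II(z;y),\qquad w=\alpha+\beta,\\
\df=\log|A|-\HH(z),\qquad\hgt=\max\{\HH(xa),\HH(ya)\}-\log|A|.
\end{gather*}
The \emph{reverse} of $\T$ is $(E,z^{-1},y)$; reversal exchanges $\alpha$ and $\beta$. If $v$ determines $z$ then $\HH(y\mid v)=\HH(x\mid v)$, so
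\begin{equation}\label{eq:shift}
\II(v;y)-\II(v;x)=\HH(y)-\HH(x)=\beta-\alpha.
\end{equation}
The same argument with $xa$ in place of $x$ gives $|\HH(ya)-\HH(xa)|\le w$.

Take independent copies $(E_i,z_i,x_i)$, $i=1,2$, of $\T$, and put
\[
U=x_1x_2^{-1},\qquad V=y_1y_2^{-1}=z_1Uz_2^{-1}.
\]
The \emph{twist} of $\T$ is $\tau(\T)=\II(z_1;U,V)$. It is unchanged by reversal, which exchanges $U$ and $V$.

\begin{lemma}\label{lem:init}
We have $\tau(\T)\le\df+2\hgt+2w$.
\end{lemma}
\begin{proof}
Given $U$ and $V$, the element $z_1$ determines $z_2$. Hence
\[
\HH(z_1\mid U,V)=\HH(z_1,z_2\mid U)-\HH(V\mid U)\ge2\HH(z)-2\alpha-\HH(V).
\]
By \eqref{eq:ruzsa}, $\HH(V)\le2\HH(ya)-\log|A|\le\log|A|+2\hgt$.
\end{proof}

A \emph{pair} consists of triangles $\T=(E,z,x)$ and $\T_0=(E,z,x_0)$ in which $(E,z)$ has the same law. We shall improve $\T$, and use $\T_0$ only to measure the twist. For a pair, $\alpha,\beta,w,\df,\hgt$ refer to $\T$, while $\alpha_0,\beta_0,w_0$ refer to $\T_0$. We set $\tau=\tau(\T_0)$ and $w^+=w+w_0$. Reversing a pair means reversing both triangles.

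Always realise a pair with $x$ and $x_0$ conditionally independent given $(E,z)$, and put $\xi=(x,x_0)$. Then $\II(z;\xi)\le\alpha+\alpha_0\le w^+$. Let $z'$ be a conditionally independent copy of $z$ given $(E,\xi)$, and put
\[
u=zz'^{-1},\qquad y'=z'x,\qquad y_0'=z'x_0,\qquad e=\II(z;z'\mid x).
\]
Note that $y=uy'$, and that exchanging $z$ and $z'$ preserves the joint law. Define two new pairs:
\[
\text{the \emph{sum}:}\ \ (E,u,y'),\ (E,u,y_0');\qquad
\text{the \emph{fibre}:}\ \ ((E,u),z,x),\ ((E,u),z,x_0).
\]
Subscripts $s$ and $f$ denote their parameters.

\begin{lemma}[fibring inequality for the twist]\label{lem:twist}
We have
\[
\tau_s+\tau_f\le2\tau+4w^+.
\]
Passing to the sum or the fibre increases $\df$ by at most $2\tau+4w^+$, multiplies $w^+$ by at most $12$, and does not increase $\hgt$.
\end{lemma}
\begin{proof}
Take two independent copies of $(E,\xi,z,z')$, and write $\Xi=(\xi_1,\xi_2)$. Form $U$ and $V=z_1Uz_2^{-1}$ from the two copies of $\T_0$, and put $V'=z_1'Uz_2'^{-1}$. Then $\Xi$ determines $U$, and $V=u_1V'u_2^{-1}$. Put $g=\HH(z_1\mid\Xi,V)$. Since
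\[
\II(z_1;\Xi\mid U,V)\le\II(z_1,z_2;\Xi\mid U)\le\II(z_1,z_2;\Xi)\le2w^+,
\]
we have
\begin{equation}\label{eq:g}
g\ge\HH(z)-\tau-2w^+.
\end{equation}
By definition,
\[
\tau_s=\HH(u)-\HH(u_1\mid V,V'),\qquad\tau_f=\HH(z\mid u)-\HH(z_1\mid U,V,u_1,u_2).
\]
The two positive terms add up to $\HH(z,z')\le2\HH(z)$. As $(V,V',u_1)$ determines $u_2$, the two subtracted terms add up to at least
\[
\HH(u_1\mid\Xi,V,V')+\HH(z_1\mid\Xi,V,V',u_1)=\HH(z_1,z_1'\mid\Xi,V,V')=2g.
\]
The last equality holds because $(z_1,V)$ and $(z_1',V')$ are independent and identically distributed given $\Xi$. The first claim now follows from \eqref{eq:g}.

Let $h=\HH(z\mid\xi)$. Then $\HH(u)\ge h\ge\HH(z)-w^+$, which bounds $\df_s$. Given $\Xi$, the variables $z_1$, $z_1'$ and $Uz_2^{-1}$ are independent, so \eqref{eq:ruzsa} gives
\[
\HH(u\mid\xi)+h\le2\HH(V\mid\Xi)=2(2h-g).
\]
Therefore $\HH(z\mid u)\ge2h-\HH(u\mid\xi)\ge2g-h\ge\HH(z)-2\tau-4w^+$, which bounds $\df_f$.

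Finally, $\II(z,z';\xi)\le2w^+$. By \eqref{eq:shift} and symmetry, the information between $(z,z')$ and any one of $x,y,y',x_0,y_0,y_0'$ is at most $3w^+$. This bounds each of the four terms of $w_s^+$ and of $w_f^+$. The claim about $\hgt$ is immediate.
\end{proof}

\begin{lemma}\label{lem:info}
We have
\[
\alpha_s=\beta_s,\qquad\alpha_f\le2\alpha+e,\qquad\alpha_s+\beta_f\le w+e.
\]
Moreover, there is a triangle $\tilde\T$, with the same law of $(E,z)$, such that $w(\tilde\T)\le w-\beta_f+e$ and $\hgt(\tilde\T)\le\hgt+w(\tilde\T)$.
\end{lemma}
\begin{proof}
The first claim holds by symmetry. Put $d=\II(z;z')$. The chain rule gives $\II(z,z';x)=2\alpha+e-d$, which is an upper bound for $\alpha_f$. By \eqref{eq:shift},
\begin{equation}\label{eq:cons}
\alpha_s+\beta_f=\II(u;y)+\II(z;y\mid u)=\II(z,z';y)=w+e-d.
\end{equation}

Now keep $(E,u,y)$, and sample $(\tilde z,\tilde z')$ from the law of $(z,z')$ given $(E,u)$, conditionally independently of $y$. Put $\tilde x=\tilde z^{-1}y=\tilde z'^{-1}y'$ and $\tilde\T=(E,\tilde z,\tilde x)$. Exchanging $(\tilde z,y)$ with $(\tilde z',y')$ preserves the law and fixes $\tilde x$, so $\II(\tilde z';\tilde x)=\alpha(\tilde\T)$. Hence
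\[
\alpha_s=\II(\tilde z,\tilde z';y)=\II(\tilde z;y)+\II(\tilde z';\tilde x\mid\tilde z)\ge\beta(\tilde\T)+\alpha(\tilde\T)-d.
\]
Together with \eqref{eq:cons} this bounds $w(\tilde\T)$. The bound on $\hgt(\tilde\T)$ holds because the law of $(E,y)$ is unchanged.
\end{proof}

We call the replacement of $\T$ by $\tilde\T$ a \emph{resampling}. It does not affect $\T_0$. The error $e$ is removed by one further operation, which we call a \emph{refinement}.

\begin{lemma}\label{lem:refine}
A pair can be replaced by one in which $\alpha_0$ has decreased by at least $e$, and $\alpha$, $\beta$ and $\hgt$ have not increased. This multiplies $w^+$ by at most $3$, and increases $\tau$ and $\df$ by at most $4w^+$.
\end{lemma}
\begin{proof}
Let $E^*=(E,x,z')$. Sample $x^*$ from the law of $x$ given $(E,z)$, conditionally independently of everything else. The new pair is $(E^*,z,x^*)$, $(E^*,z,x_0)$. Since $x^*$ is independent of $E^*$ given $(E,z)$, none of $\alpha,\beta,\hgt$ increases.

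In the remaining formulas the suppressed environment is $E$. As $z$ and $z'$ are independent given $\xi$,
\[
\II(z;x_0\mid x,z')=\II(z;x_0\mid x)-e\le\alpha_0-e.
\]
Also $\II(z,x_0;x,z')\le\alpha+\II(z';\xi)\le2w^+$. Conditioning on $(x,z')$ therefore increases $\beta_0$ and $\df$ by at most $2w^+$. It increases $\tau$, which involves two copies, by at most $4w^+$.
\end{proof}

\section{Slow growth in an arbitrary group}\label{sec:slow}
Say that a pair has \emph{size $\sigma$ with tolerance $\eta$} if
\[
\text{(a) }\ w\le\sigma/2,\qquad\text{or}\qquad\text{(b) }\ \alpha\le\eta\text{ and }\beta\le\sigma.
\]
For Gaussians, $\sigma$ is proportional to the ratio of the variances of $z$ and $x$. Sums double it and fibres halve it. The next lemma recovers enough of this behaviour in general.

\begin{lemma}\label{lem:step}
Suppose that a pair has size $\sigma>0$ with tolerance $\eta>0$, and that $w^+\le B\eta$. After $O_B(1)$ reversals, refinements and resamplings that decrease $w$, there is $\theta\in[0,1]$ with the following property. The sum has size $4\theta\sigma+8\eta$, and the fibre or its reverse has size $(1-\theta)\sigma+8\eta$, both with tolerance $3\eta$.
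\end{lemma}
\begin{proof}
At most $\alpha_0/\eta$ refinements are needed to reach $e\le\eta$.

In case (b), refine until $e\le\eta$. Lemma \ref{lem:info} gives $\alpha_f\le3\eta$ and $\alpha_s+\beta_f\le\sigma+2\eta$. Take $\theta=\min\{\alpha_s/\sigma,1\}$. The sum satisfies (a) and the fibre satisfies (b), with the stated sizes.

In case (a), reverse if necessary so that $\alpha\le\sigma/4$, and then refine until $e\le\eta$. If $\beta_f>2\eta$, resample and start again. Each resampling decreases $w$ by more than $\eta$, so there are at most $B$ of them. By induction the total number of operations is $O_B(1)$. At the end we have $\beta_f\le2\eta$, and Lemma \ref{lem:info} gives $\alpha_f,\alpha_s\le\sigma/2+\eta$. The sum satisfies (a) and the reversed fibre satisfies (b), with $\theta=1/2$.
\end{proof}

\begin{prop}\label{prop:stage}
For each $n\ge3$ there is $B=B(n)\ge2$ with the following property. Suppose that $\omega>0$, that $N\ge B\omega$, and that a triangle $\T$ has $w\le\omega$, $\df\le N$ and $\hgt\le N$. Then there is a triangle with
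\[
w\le\omega/n,\qquad\df\le O(\log^2n)N,\qquad\hgt\le\hgt(\T)+B\omega.
\]
The constant implied in $O(\log^2n)$ is absolute.
\end{prop}
\begin{proof}
Put
\[
\Lambda=\log4n,\qquad\kappa=\frac1{2400\Lambda^2},\qquad T=\lceil1200\Lambda^2\rceil+1,\qquad\eta_t=\frac{3^{t-T}\kappa\omega}{16n}.
\]
Start from the pair $(\T,\T)$. It has size $\sigma_0=2\omega$ with tolerance $\eta_0$, and $\tau\le4N$ by Lemma \ref{lem:init}. At step $t$ we apply Lemma \ref{lem:step} with tolerance $\eta_t$, and pass to one of the two pairs that it offers. We stop as soon as the size $\sigma$ is at most $e^{-\Lambda}\sigma_0=\omega/2n$.

By induction, the first $T$ steps involve $O_n(1)$ operations, and $w^+=O_n(\omega)$ throughout them. These constants do not depend on $N$. So all the error terms that are multiples of $w^+$ add up to $O_n(\omega)$, which is at most $\kappa B\omega\le\kappa N$ if $B$ is large enough. Also $8\eta_t\le\kappa\sigma$ until we stop.

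Write $\rho=\tau+N$, and consider the potential
\[
\Phi=\log\sigma+\Lambda\log\rho.
\]
We claim that each step can be chosen to decrease $\Phi$ by at least $1/(400\Lambda)$. Let $\sigma$ and $\rho$ be the values before the step, and write $\rho_f=(1+\delta)\rho$. Lemmas \ref{lem:twist} and \ref{lem:step} give
\[
\rho_s\le(1-\delta+2\kappa)\rho,\qquad\sigma_s\le(4\theta+\kappa)\sigma,\qquad\sigma_f\le(1-\theta+\kappa)\sigma.
\]
Hence $\rho_s\rho_f\le(1-\delta^2+6\kappa)\rho^2$ and $\sigma_s\sigma_f\le(1-(1-2\theta)^2+6\kappa)\sigma^2$. The two possible changes in $\Phi$ therefore add up to at most
\[
-(1-2\theta)^2-\Lambda\delta^2+12\Lambda\kappa.
\]
If $\theta\le1/4$ or $|\delta|\ge1/(10\Lambda)$, this is at most $-1/(200\Lambda)$, and one of the two choices works. Otherwise the fibre changes $\Phi$ by at most $\log(3/4+\kappa)+1/10<-1/10$. This proves the claim.

Until we stop we have $\sigma>e^{-\Lambda}\sigma_0$ and $\rho\ge N\ge\rho_0/5$, so $\Phi>\Phi_0-3\Lambda$. Thus we stop within $T$ steps, and then $w\le\sigma+\eta_T\le\omega/n$. Before each step, the inequality $\Phi\le\Phi_0$ gives $\log\rho\le\log\rho_0+1$. By Lemma \ref{lem:twist}, each step therefore increases $\df$ by $O(N)$. Only resampling increases $\hgt$, and it does so by at most $w^+$ each time.
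\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:slow}]
Let $L=\log K$. If $z$ and $x$ are independent and uniform on $A$, then $w\le L$, $\df=0$ and $\hgt\le L$. Choose $n=n(\eps)$ so that the factor $O(\log^2n)$ in Proposition \ref{prop:stage} is at most $n^{\eps/2}$. Applying the proposition $i$ times gives a triangle with
\[
w\le n^{-i}L,\qquad\hgt\le3BL,\qquad\df\le3Bn^{\eps i/2}L.
\]
Put $\delta=(80m)^{-2}$, and take the least $i$ with $n^{-i}L\le\delta$. Then $\df\le N$ for some $N=O_\eps(m^\eps L^{1+\eps})$, and we may assume $N\ge3BL$.

Let $h=\HH(xa)+\HH(ya)-2\log|A|$. For each value of the environment, the quantities $w$, $h$ and $\df+h+\alpha$ are non-negative. For the last of these, note that $\HH(z)\le\HH(y)+\alpha\le\HH(ya)+\alpha$. By Markov's inequality we may fix the environment so that
\[
w\le4\delta,\qquad h=O_\eps(L),\qquad\df+h+\alpha=O(N).
\]

Let $\mu$ and $\nu$ be the laws of $x$ and $y$, and let $\mu_s$ be the law of $x$ given $z=s$. In terms of relative entropy, $w$ is the mean of $D(\mu_s\|\mu)+D(s\mu_s\|\nu)$. Let $Z$ be the set of $s$ for which this quantity is at most $8\delta$, so that $\mathbb P(z\in Z)\ge1/2$. Conditioning on whether $z\in Z$ increases the mean of the non-negative quantity $\df+h+\alpha$ by at most $\log2$. It is therefore $O(N)$ given $z\in Z$, and so
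\[
|Z|\ge e^{-O(N)}|A|.
\]

Let $\mu'$ and $\nu'$ be the laws of $xa$ and $ya$. Pinsker's inequality gives $\|s\mu'-\nu'\|\le4\sqrt\delta$ in total variation for $s\in Z$. Hence $\|g\mu'-\mu'\|\le1/10$ for all $g\in(Z^{-1}Z)^m$. We have $\mu'\le1/|A|$ pointwise and $\HH(\mu')\le\log|A|+h$. By Markov's inequality the set $F=\{\mu'\ge e^{-10h}/|A|\}$ has $\mu'(F)\ge9/10$, and clearly $|F|\le e^{10h}|A|$. For $g$ as above we get $\mu'(F\cap gF)\ge7/10$, so $|F\cap gF|\ge|A|/2$. Summing over $g$ gives
\begin{equation}\label{eq:Zm}
|(Z^{-1}Z)^m|\le2|F|^2/|A|\le2e^{20h}|A|.
\end{equation}

It remains to move $Z$ into $A^2$. For $s\in Z$ we have $\nu'(sF)\ge1/2$. Taking $\bar x\sim\mu$ and $\bar y\sim\nu$ independent, we obtain
\[
\frac{e^{-10h}}{2|A|}\le\sum_g(s\mu')(g)\nu'(g)\le\frac{\mathbb P(\bar y^{-1}s\bar x\in A^2)}{|A|}.
\]
We may therefore fix $\bar x$ and $\bar y$ so that $Z_1=\bar y^{-1}Z\bar x\cap A^2$ has at least $\frac12e^{-10h}|Z|$ elements. Put $S=Z_1^{-1}Z_1\subseteq A^4$. It is conjugate to a subset of $Z^{-1}Z$, so \eqref{eq:Zm} gives $|S^m|\le K^{O_\eps(1)}|A|$. By the covering lemma, $A$ is covered by $|A^3|/|Z_1|=e^{O(N)}$ left translates of $S$.
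\end{proof}

\section{A preliminary structure theorem for soluble groups}\label{sec:series}
In this section and the next, $G$ is a soluble group with a finite symmetric generating set $S$, and
\begin{equation}\label{eq:slow}
|S^{m+2}|\le2^N|S|,\qquad m\ge N^b.
\end{equation}
Here $N\ge2$ is an integer and $b$ is a large absolute constant. By \eqref{eq:fib}, the image of $S$ in any quotient of $G$ satisfies $|S^m|\le2^N|S|$. The lemmas below use only this inequality, so they apply in quotients. We call an element \emph{short} if its word length is $N^{O(1)}$. All such exponents are absolute, and $b$ is chosen last, much larger than all of them.

The counting in this section is a version, relative to $|S|$, of arguments of Milnor \cite{milnor} and Gleason; compare \cite[Lemma 2.1]{toi}. Short generators for the derived series are also used by Eberhard and Maini \cite{em}.

\begin{lemma}\label{lem:count}
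Let $M_0\subseteq\dots\subseteq M_t$ be subgroups. Let $Y_i\subseteq M_i\cap S^R$ be sets such that $y^{-1}y'\notin M_{i-1}S^2M_{i-1}$ for distinct $y,y'\in Y_i$. If $tR<m$ then $\prod_{i=1}^t|Y_i|\le2^N$.
\end{lemma}
\begin{proof}
The products $y_t\cdots y_1s$, with $y_i\in Y_i$ and $s\in S$, lie in $S^m$. They are distinct, as one sees by considering the largest index at which two tuples $(y_i)$ differ.
\end{proof}

Taking $|Y_i|=2$ gives the following consequence.
\begin{itemize}
\item[$(*)$] Let $M$ be a subgroup, and let $S^2\cap M\subseteq M_0\subsetneq\dots\subsetneq M_t\subseteq M$ be a chain of subgroups in which every $M_i\setminus M_{i-1}$ contains a short element. Then $t\le N$.
\end{itemize}

Suppose that $M$ is the normal closure of a subset of $S^R$, where $2\le R\le N^{O(1)}$. By $(*)$, two consecutive groups $\langle M\cap S^{R+2j}\rangle$, $0\le j\le N+1$, coincide. That group is then normal, so it equals $M$. Hence $M$ is generated by elements of length at most $R+2N$. In particular, if normal subgroups $P$ and $Q$ are generated by elements of length at most $R$, where $N\le R\le N^{O(1)}$, then $[P,Q]$ is generated by elements of length at most $6R$. So forming $O(\log N)$ nested commutator subgroups preserves generation by short elements.

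\begin{lemma}\label{lem:abelian}
If $G\ne1$ then $G$ has a non-trivial abelian normal subgroup generated by short elements.
\end{lemma}
\begin{proof}
Let $G^{(i)}$ be the last term of the derived series that meets $S^2$ non-trivially. Let $P$ be the normal closure of $S^2\cap G^{(i)}$, which is generated by short elements. We are done if $Q_0=[P,P]$ is trivial. Otherwise it suffices to show that $Q_0$ has derived length $O(\log N)$, since its last non-trivial derived subgroup will then do. Note that $S^2\cap Q_0=\{1\}$.

Let $Q\subseteq Q_0$ be a non-trivial normal subgroup of $G$ generated by short elements. By $(*)$ it is generated by at most $N$ elements. So for some prime $p$ the quotient $Q/[Q,Q]Q^p$ is a non-zero vector space of dimension at most $N$. By (Za) there is $\ell=O(\log N)$, independent of $Q$, such that $D=G^{(\ell)}$ centralises this space. Thus
\begin{equation}\label{eq:nak}
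[Q,D]\subsetneq Q.
\end{equation}

For $k=2^{j_1}+\dots+2^{j_s}$ with $j_1>\dots>j_s\ge0$, define the left-normed commutator subgroup
\[
Q_k=[Q_0,D^{(j_1)},\dots,D^{(j_s)}].
\]
The three subgroups lemma gives $[Q,D^{(j)}]\subseteq[Q,D^{(j-1)},D^{(j-1)}]$ for every normal $Q$. Applying this to each carry in the addition $k\mapsto k+1$ shows that $Q_{k+1}\subseteq[Q_k,D]$.

Choose $j$ with $N<2^j\le2N$. Each $Q_k$ with $k\le2^j$ is generated by short elements. If $Q_{2^j}\ne1$, then \eqref{eq:nak} shows that these groups strictly decrease, contrary to $(*)$. Hence $G^{(\ell+j)}$ centralises $Q_0$, and so $Q_0^{(\ell+j+1)}=1$.
\end{proof}

\begin{prop}\label{prop:series}
There are $t\le N$ and normal subgroups
\[
1=M_0\subseteq M_0'\subseteq M_1\subseteq M_1'\subseteq\dots\subseteq M_t\subseteq M_t'=G
\]
such that $M_i'\subseteq S^2M_i$, and each $M_i/M_{i-1}'$ is abelian and generated by short elements.
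\end{prop}
\begin{proof}
Given $M_i$, let $M_i'$ be maximal among normal subgroups with $M_i\subseteq M_i'\subseteq S^2M_i$. If $M_i'\ne G$, obtain $M_{i+1}$ by applying Lemma \ref{lem:abelian} to $G/M_i'$. Then $M_{i+1}/M_i$ is generated by elements of length at most some $R=N^{O(1)}$.

Some element of $S^{R+2}\cap M_{i+1}$ lies outside $S^2M_i$. Otherwise $S^2M_i\cap M_{i+1}$ would be closed under multiplication by these generators, so it would equal $M_{i+1}$, contradicting maximality. By Lemma \ref{lem:count} the process stops with $t\le N$.
\end{proof}

\begin{prop}\label{prop:exp}
If moreover all elements of $G$ have order at most $r$, and $m\ge rN^b$, then $G=S^m$.
\end{prop}
\begin{proof}
Work in $G/M_{i-1}'$, and let $Z=M_i/M_{i-1}'$ have generators of length at most $R=N^{O(1)}$. Put $Z_0=1$. If $Z\not\subseteq S^2Z_j$, adjoin generators to $Z_j$ one at a time, and let $Z_{j+1}$ be the first resulting subgroup not contained in $S^2Z_j$. Then $Z_{j+1}\subseteq S^{rR+2}Z_j$, so $Z_{j+1}$ contains an element of $S^{rR+2}$ outside $S^2Z_j$. As $Z$ is abelian, this element also lies outside $Z_jS^2Z_j$.

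By Lemma \ref{lem:count} there are at most $N$ steps, so $Z\subseteq S^{(N+1)(rR+2)}$. Multiplying these inclusions along the series gives the result.
\end{proof}

\section{Soluble groups}\label{sec:sol}
\begin{prop}\label{prop:sol}
Under the hypothesis \eqref{eq:slow} there are subgroups $H\lhd C\subseteq G$ such that $[G:C]\le(2N)!$, $H\subseteq S^{O_N(1)}$, and $C/H$ is nilpotent of step at most $N$.
\end{prop}

Suppose that this fails for some $N$. We may take $m=N^b$. Choose counterexamples $(G_k,S_k)$ admitting no such $H$ inside $S_k^k$, and let $(G,S)$ be their ultraproduct. It inherits the series of Proposition \ref{prop:series}. Subgroups are internal unless we say otherwise, and the constants in $O(\cdot)$ are standard.

Call a set \emph{bounded} if it lies in $S^k$ for some standard $k$, and let $G_b$ be the external group of bounded elements. By \L o\'s's theorem, it is enough to find $C$ of index at most $(2N)!$ such that the term $\gamma_{N+1}(C)$ of its lower central series is bounded.

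Lemma \ref{lem:count} and $(*)$ also hold for external subgroups and standard finite sets $Y_i$, with the same proof. By \eqref{eq:fib}, the set $S^k\cap Z$ has doubling $O(1)$ for every subgroup $Z$ and every standard $k\ge2$. The same is true in quotients.

We need the following standard consequence of (GR).

\begin{lemma}\label{lem:prog}
Let $W$ be an internal finite symmetric subset of an abelian group $Z$ with $|2W|=O(|W|)$. Let $\Lambda=\bigcup_kkW$, the union being over standard $k$. Then there are an internal subgroup $F\subseteq O(1)W$, a standard $n$, numbers $L_i\ge1$ and an internal homomorphism $f$ from $\Gamma={}^*\Z^n$ to $Z/F$ that restricts to an isomorphism
\[
\Gamma_b=\{v\in\Gamma:v_i=O(L_i)\}\longrightarrow\Lambda/F.
\]
Each box $\{|v_i|\le kL_i\}$ maps into the image of some $k'W$, and the image of $W$ lies in the image of such a box.
\end{lemma}
\begin{proof}
All of this except injectivity follows from (GR). Choose such data with $n$ minimal, and suppose that $0\ne v\in\Gamma_b\cap\ker f$. Write $v=qv'$ with $v'$ primitive and $q\ge1$. The group $f({}^*\Z v')$ consists of the images of $0,v',\dots,(q-1)v'$, so we may absorb it into $F$.

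Replace $\Gamma$ by $\Gamma/{}^*\Z v'$, and the box by its projection. A lattice point in a standard dilate of the projection lifts to $\Gamma_b$. By (Ma) the projection is comparable to a box in some basis. The sides of this box are not infinitesimal, since $\Gamma_b$ contains a basis of $\Gamma$. This contradicts the minimality of $n$.
\end{proof}

Since $\Gamma$ is torsion-free, $F$ is the largest internal subgroup contained in $\Lambda$.

\begin{proof}[Proof of Proposition \ref{prop:sol}]
\emph{Step 1: linearising the abelian factors.} Work in $G/M_{i-1}'$, and let $Z=M_i/M_{i-1}'$. By $(*)$ there is $2\le R\le N^{O(1)}$ such that $W=S^R\cap Z$ generates $Z$ internally, and such that $W$ and $S^{R+2}\cap Z$ generate the same external group $\Lambda$. Then $G_b$ normalises $\Lambda$. Apply Lemma \ref{lem:prog}. The subgroup $F$ is normal in $G$, and $f$ is onto $Z/F$.

Conjugation by $g\in G_b$ induces an automorphism of $\Gamma_b$ that is internal on each box. By internal induction it is given by a matrix $\pi(g)\in GL_n({}^*\Z)$, and $f$ intertwines $\pi(g)$ with conjugation by $g$. Since $\pi(g)$ preserves $\Gamma_b$, its $(k,l)$ entry is $O(L_k/L_l)$. Group the indices according to the order of magnitude of $L_k$. Then $\pi$ is block triangular, and its diagonal blocks have standard integer entries. Decomposing these blocks over $\Q$, we obtain an invariant flag
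\[
0=\Gamma_0\subset\Gamma_1\subset\dots\subset\Gamma_s=\Gamma
\]
on whose factors $G_b$ acts by $\Q$-irreducible representations $\pi_j:G_b\to GL_{n_j}(\Z)$, with $\sum n_j=n$. Each $\pi_j(S^k)$ is an internal set of standard matrices, and so is finite.

\emph{Step 2: the ranks $n$ of all the abelian factors add up to at most $N$.} Let $n'=\min\{n,N+1\}$. The image of $W$ spans $\Gamma/2\Gamma$, so it contains $n'$ elements independent modulo $2$. Let $X$ be the set of their subset sums, and let $W_0\subseteq\Gamma$ be the image of $S^2\cap Z$. The set $X+\{2v:v\in W_0\}$ has $2^{n'}|W_0|$ elements. We may therefore greedily choose $2^{n'}$ of them whose non-zero differences lie outside $W_0$.

These lift to a set $Y_i$ of short elements of $M_i$ with $y^{-1}y'\notin S^2M_{i-1}'$ for distinct $y,y'\in Y_i$. Lemma \ref{lem:count} shows that the numbers $n'$ add up to at most $N$. In particular $n'=n$ for every factor.

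\emph{Step 3: each $\pi_j(G_b)$ is finite.} Intersect the series of Proposition \ref{prop:series} with $G_b$ and apply $\pi_j$. The resulting factors are abelian or finite, because $G_b\cap M_k'\subseteq S^2(G_b\cap M_k)$. Hence $\pi_j(G_b)$ is virtually soluble.

Suppose that it is infinite. Then some irreducible complex constituent has infinite image. This constituent is induced from a primitive representation $\chi$, also with infinite image, of a subgroup of index at most $N$. By the Lie--Kolchin--Mal'cev theorem, the image of $\chi$ has a triangularisable normal subgroup of finite index. By Clifford's theorem and primitivity, that subgroup is scalar. So $\det\chi$ has infinite image.

The domain of $\chi$ is generated by the images of elements of length at most $2N$, and these images are finite in number. One of them therefore has determinant of infinite order. Thus there is $g\in S^{2N}$ such that $\pi_j(g)$ has an eigenvalue that is not a root of unity. By (BM), $\pi(g)$ has an eigenvalue $\lambda$ with $|\lambda|^q\ge4$ for some $q=O(N^3)$.

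Let $\psi:\Gamma\to{}^*\C$ be a non-zero internal linear map with $\psi\circ\pi(g)=\lambda\psi$. Choose $v\in W$ on whose image $|\psi|$ is largest. The $2^{N+1}$ elements
\[
\prod_{k=1}^{N+1}\big(g^{qk}vg^{-qk}\big)^{\epsilon_k},\qquad\epsilon_k\in\{0,1\},
\]
are short, and their $\psi$-values differ pairwise by more than $|\psi(v)|$. So no quotient of two of them lies in $S^2\cap Z\subseteq W$. This contradicts Lemma \ref{lem:count}.

\emph{Step 4: the subgroup $C$.} The groups $f(\Gamma_j)$ are normalised by $G$, and $G$ acts on $f(\Gamma_j)/f(\Gamma_{j-1})$ through a group of order at most $|\pi_j(G_b)|$. Let $C$ be the common centraliser of these sections, over all the abelian factors. By (Mi) and Step 2,
\[
[G:C]\le\prod(2n_j)!\le(2N)!.
\]
We now have a normal series of $G$ of standard length. Each factor is either bounded in the relevant quotient, or abelian and centralised by $C$. At most $N$ factors are of the second kind.

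\emph{Step 5: $\gamma_{N+1}(C)$ is bounded.} We descend this series, proving that $\gamma_{c+1}(C)$ is bounded modulo each term, where $c$ counts the factors of the second kind above that term. A bounded factor causes no difficulty. For a factor of the second kind we prove an analogue of \cite[Proposition 4.1]{toi}, by averaging.

Pass to the quotient by the next term, and call the factor $Z$. Put $C'=CZ$ and $D=\gamma_{c+1}(C)Z$. Then $Z$ is central in $C'$ and $D\lhd C'$. For some standard $k$, the set $B=S^k\cap C'$ generates $C'$ and $D=(B\cap D)Z$. It suffices to show that $[D,C']$ is bounded.

Let $Q=D/Z$. Choose an internal section $\sigma:Q\to B\cap D$, and write $\sigma(q)\sigma(q')=\sigma(qq')\zeta(q,q')$. Apply Lemma \ref{lem:prog} to $W=S^{4k}\cap Z$, which contains every $\zeta(q,q')$. Denote the image of $z\in\Lambda$ in $\Gamma_b$ by $\bar z$. Let $\phi(q)\in{}^*\R^n$ be the average of $\bar\zeta(q,q'')$ over $q''\in Q$. Averaging the cocycle identity gives
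\[
\phi(qq')+\bar\zeta(q,q')=\phi(q)+\phi(q').
\]
So $\Psi(\sigma(q)z)=\phi(q)+\bar z$ defines a homomorphism from the external group $D_b=\sigma(Q)\Lambda$ to ${}^*\R^n$. All the $\phi(q)$ lie in a single box, so $\ker\Psi$ is internal and bounded.

Each $g\in B$ normalises $D_b$, by the choice of $W$, and centralises $\Lambda$. The map $d\mapsto\Psi(g^{-1}dg)-\Psi(d)$ therefore induces an internal homomorphism from the internally finite group $Q$ to ${}^*\R^n$. Any such homomorphism vanishes. Hence $[d,g]\in\ker\Psi$ for all $d\in D_b$ and $g\in B$. It follows that $\ker\Psi$ is normal in $C'$ and contains $[D,C']$, as required.
\end{proof}

\section{Residually soluble groups}\label{sec:resid}
Let $A$ be a $K$-approximate subgroup of a residually soluble group, so that $|A^3|\le K^2|A|$. Let $L=\log K$, and take $r=1$ when proving Theorem \ref{thm:main}. Fix $0<\eps\le1/(2b)$.

By Theorem \ref{thm:slow} there is $B=B(\eps)\ge2$ such that for each $m$ we can find a symmetric set $S\subseteq A^4$ with the following properties, where $N=\lceil Bm^\eps L^{1+\eps}\rceil$:
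\[
A\text{ is covered by }2^N\text{ left translates of }S,\qquad|S^{m+2}|\le2^N|S|,\qquad|S^m|\le K^B|A|.
\]
Take $m=\lceil r^2(2BL^2)^{2b}\rceil$. Then
\[
rN^b\le r(2BL^2)^bm^{1/2}\le m,\qquad N=O_\eps\big(r^{2\eps}L^{1+(4b+1)\eps}\big).
\]
Since $\eps$ is arbitrary, it suffices to prove the theorems with these exponents.

For any $M$ there is a homomorphism $\pi$ from $\langle S\rangle$ onto a soluble group that is injective on $S^M$: take the product of finitely many homomorphisms to soluble groups. If $M\ge m+2$ then $\pi(S)$ satisfies \eqref{eq:slow}. We lift the conclusions through $\pi$ as in \cite[\S6]{toi}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $M$ large in terms of $m$ and $N$. Proposition \ref{prop:sol} gives $\bar H\lhd\bar C\subseteq\pi(\langle S\rangle)$, with $\bar H\subseteq\pi(S^k)$ for some $k=O_N(1)$ that does not depend on $M$. Put $C=\pi^{-1}(\bar C)$ and $H=S^k\cap\pi^{-1}(\bar H)$.

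The group $C$ has index at most $(2N)!$ in $\langle S\rangle$, so it is generated by $X=C\cap S^{2(2N)!}$. Injectivity of $\pi$ on $S^M$ shows that $H$ is a subgroup normalised by $X$, and that it contains every simple commutator of weight $N+1$ in elements of $X$. Hence $H\lhd C$, and $C/H$ is nilpotent of step at most $N$. Finally, $H\subseteq A^{4k}$, and $A$ is covered by $2^N(2N)!=\exp(O(N\log N))$ left cosets of $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exp}]
Take $M=m+2$. Proposition \ref{prop:exp} gives $\pi(S^{m+1})=\pi(S^m)$, and so $S^{m+1}=S^m$. Thus $\langle S\rangle=S^m$ is a finite soluble subgroup of $A^{4m}$, of order at most $K^B|A|$. It has a subnormal series whose indices are primes, each at most $r$. The first term of order at most $|A|$ has index at most $rK^B$, and $A$ is covered by $2^NrK^B$ of its left cosets.
\end{proof}

\begin{thebibliography}{99}
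\bibitem{bm} P. E. Blanksby and H. L. Montgomery, Algebraic integers near the unit circle, \emph{Acta Arith.} 18 (1971), 355--369.
\bibitem{bg} E. Breuillard and B. Green, Approximate groups II: the solvable linear case, \emph{Q. J. Math.} 62 (2011).
\bibitem{bgt} E. Breuillard, B. Green and T. Tao, The structure of approximate groups, \emph{Publ. Math. IH\'ES} 116 (2012), 115--221.
\bibitem{cs} E. Croot and O. Sisask, A probabilistic technique for finding almost-periods of convolutions, \emph{Geom. Funct. Anal.} 20 (2010).
\bibitem{em} S. Eberhard and E. Maini, The growth of residually soluble groups, arXiv:2511.07018.
\bibitem{gh} N. Gill and H. A. Helfgott, Growth in solvable subgroups of $GL_r(\Z/p\Z)$, \emph{Math. Ann.} 360 (2014).
\bibitem{ggmt} W. T. Gowers, B. Green, F. Manners and T. Tao, On a conjecture of Marton, \emph{Ann. of Math.} 201 (2025).
\bibitem{ggmt2} W. T. Gowers, B. Green, F. Manners and T. Tao, Marton's conjecture in abelian groups with bounded torsion, arXiv:2404.02244.
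\bibitem{gr} B. Green and I. Z. Ruzsa, Freiman's theorem in an arbitrary abelian group, \emph{J. London Math. Soc.} 75 (2007).
\bibitem{jkr} Y. Jing, Z. Kong and S. Roy, Projection and fibering in groups of bounded exponent, arXiv:2609.13021.
\bibitem{milnor} J. Milnor, Growth of finitely generated solvable groups, \emph{J. Differential Geom.} 2 (1968).
\bibitem{intmat} M. Newman, \emph{Integral matrices}, Academic Press, 1972.
\bibitem{newman} M. F. Newman, The soluble length of soluble linear groups, \emph{Math. Z.} 127 (1972).
\bibitem{rag} R. Raghavan, Improved bounds for the Freiman--Ruzsa theorem, arXiv:2512.11217.
\bibitem{sanders} T. Sanders, On the Bogolyubov--Ruzsa lemma, \emph{Anal. PDE} 5 (2012).
\bibitem{tao.prod} T. Tao, Product set estimates for non-commutative groups, \emph{Combinatorica} 28 (2008).
\bibitem{tao.solv} T. Tao, Freiman's theorem for solvable groups, \emph{Contrib. Discrete Math.} 5 (2010).
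\bibitem{tv} T. Tao and V. Vu, \emph{Additive combinatorics}, Cambridge University Press, 2006.
\bibitem{toi.nilp} M. C. H. Tointon, Freiman's theorem in an arbitrary nilpotent group, arXiv:1211.3989.
\bibitem{toi} M. C. H. Tointon, Approximate subgroups of residually nilpotent groups, arXiv:1509.03876.
\bibitem{toi.polylog} M. C. H. Tointon, Polylogarithmic bounds in the nilpotent Freiman theorem, arXiv:1812.06735.
\end{thebibliography}
\end{document}
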